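\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\el}{\langle}
\newcommand{\er}{\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\fk}{\textsc{fk}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
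\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}

\title[Critical Magnetization on Star-Like Graphs]{Critical Magnetization of the Quantum Ising Model on Star-Like Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground-state quantum Ising model on a star-like graph is known to have the same critical value as on $\ZZ$. We prove that it is spontaneously magnetized at this value if and only if the graph has at least three arms. This remains true for arbitrary positive couplings and fields on a finite part of the graph. We also prove that the critical classical Ising model on a book with three pages is magnetized for every coupling along the spine, which was previously known only for large couplings. The proof combines Griffiths' inequalities with a conserved current carried by two of the arms.
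\end{abstract}

\maketitle

\section{Introduction}

On a finite graph $G=(V,E)$, the quantum Ising model in a transverse field is governed by the operator
\begin{equation}
H=-\frac12\sum_{e=xy\in E}\lambda_e\s_x^{(3)}\s_y^{(3)}-\sum_{x\in V}\delta_x\s_x^{(1)}
\end{equation}
on $\bigotimes_{x\in V}\CC^2$, where $\s^{(1)},\s^{(3)}$ are the Pauli matrices and $\lambda_e,\delta_x>0$. The model is \emph{homogeneous} if $\lambda_e\equiv\lambda$ and $\delta_x\equiv\delta$. On an infinite graph, the \emph{spontaneous magnetization} at a vertex $x$ is the infinite-volume limit of the ground-state expectation of $\s_x^{(3)}$ with plus boundary condition.

The star graph with $N$ arms consists of $N$ half-lines sharing their endpoint. Bj\"ornberg~\cite{bjo} proved that on this graph, and on every star-like graph (Definition~\ref{star_def}), the homogeneous model has critical ratio $\lambda/\delta=2$, just as on $\ZZ$. His theorem leaves the critical point itself undecided. On $\ZZ$ the magnetization vanishes there~\cite{pfeuty}; see also~\cite{bjo15,dlm}. We show that a third arm changes the answer.

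\begin{theorem}\label{star_thm}
On the star graph with $N\geq3$ arms, the spontaneous magnetization is strictly positive at $\lambda/\delta=2$.
\end{theorem}

Thus the transition is discontinuous. Our main result, Theorem~\ref{main_thm}, says that a star-like graph is magnetized at the critical point exactly when it has at least three arms, whatever the parameters are on a finite part of it. The method applies to the classical model as well. The \emph{book} with $N$ pages is the product of the star graph with $\ZZ$, and its \emph{spine} is the copy of $\ZZ$ over the central vertex. Let $\beta_c=\frac12\log(1+\sqrt2)$.

\begin{theorem}\label{book_thm}
Consider the classical Ising model on the book with $N\geq 3$ pages, with any coupling $\beta_0\geq0$ on the edges of the spine and coupling $\beta_c$ on all other edges. Its spontaneous magnetization is strictly positive. If $G$ is star-like, the model on $G\times\ZZ$ with all couplings equal to $\beta_c$ has positive spontaneous magnetization if and only if $G$ has at least three arms.
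\end{theorem}

Ordering at a junction of more than two critical half-planes was predicted by Cardy~\cite{cardy} and by Igl\'oi, Turban and Berche~\cite{itb}, who found that a weak coupling between them is marginally relevant. Further support came from field theory and numerics~\cite{smp,grassberger}, and from Tsvelik's mapping of a junction of three quantum chains to the two-channel Kondo model~\cite{tsvelik}. The closest rigorous work is that of Duminil-Copin, Garban and Tassion~\cite{dgt}. By a multiscale argument they proved that the book is magnetized if $N$ is sufficiently large, or if $N=3$ and $\beta_0$ is sufficiently large, and they remark that their study extends to continuous time. To our knowledge the homogeneous model with three arms, quantum or classical, had remained open, as had all weaker couplings. Unlike~\cite{dgt}, we treat only the Ising model: our argument does not apply to other cluster weights.

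\section{Background and notation}\label{background}

We use the class of graphs introduced in~\cite{bjo}.

\begin{definition}\label{star_def}
A graph is \emph{star-like} if it is infinite, connected, locally finite and planar, and all but finitely many of its vertices have degree at most two.
\end{definition}

Deleting a large enough ball $I$ from such a graph leaves $N\geq1$ rays, each attached to $I$ by one edge. These are the \emph{arms}.

The \fk-representation lives on $G\times\RR$. Take Poisson processes of \emph{bridges} of rate $\lambda_e$ on each $e\times\RR$ and of \emph{deaths} of rate $\delta_v$ on each $v\times\RR$, and weight a configuration in a box by $2$ to the number of its components. The infinite-volume limits with free and wired boundary conditions are $\Phi^0$ and $\Phi^1$. Let $\theta^b$ be the $\Phi^b$-probability that a given point lies in an unbounded component. Whether $\theta^b>0$ does not depend on the point. We use the following standard facts; see~\cite{thesis,grimmett} for the first three and~\cite{ginibre,lebowitz} for the last.

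\begin{enumerate}
\item[(P1)] The measures are positively associated. They increase with the graph, the $\lambda_e$ and the boundary wiring, and decrease with the $\delta_v$. Given the configuration outside a region, the law inside is a random-cluster measure with the induced wiring.
\item[(P2)] The measures lie stochastically below independent percolation with rates $\lambda_e,\delta_v$, and above independent percolation with rates $\lambda_e/2,2\delta_v$. For a death that can occur at a prescribed point with a priori probability $z$, the corresponding probabilities are $z$ and $2z/(1+z)$.
\item[(P3)] The free and plus states $\el\cdot\er^0$ and $\el\cdot\er^1$ are obtained by giving the components independent uniform signs, except that unbounded components are positive under $\Phi^1$. In particular $\theta^1$ is the spontaneous magnetization.
\item[(P4)] In an Ising model with non-negative, possibly multi-spin, couplings, each correlation $\el\s_A\er$ is non-negative and non-decreasing in every coupling (Griffiths). If $\el\cdot\er'$ has smaller non-negative couplings, then (Lebowitz)
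\[
\el\s_B\er-\el\s_B\er'\geq\big|\el\s_A\s_B\er\el\s_A\er'-\el\s_A\s_B\er'\el\s_A\er\big|.
\]
\end{enumerate}

Let $\nu$ be a symmetric probability measure on $\RR$ with compact support, and put
\begin{equation}
k(t)=\int e^{-|t\eps|}\,\nu(d\eps).
\end{equation}
For $A=\{t_1<\dots<t_n\}$, let $\Pf(A)$ be the Pfaffian of the antisymmetric matrix with entries $k(t_j-t_i)$, $i<j$. It is $0$ for odd $n$ and $1$ for $n=0$.

\begin{definition}
We call $\nu$ \emph{critical} if, near $0$, it has a density bounded away from $0$ and $\infty$. We call it \emph{regular} if it has a density $\gamma^2$ on all of $\RR$, where $\gamma\geq0$ is even, of bounded variation, and positive and $C^2$ near $0$.
\end{definition}

Every $\nu$ is the spectral measure, at the first basis vector, of a Jacobi matrix with zero diagonal and off-diagonal entries $a_1,a_2,\ldots\geq0$. Consider the quantum Ising chain
\begin{equation}\label{chain}
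-\frac12\sum_{j\geq1}\Big(a_{2j-1}\,\mu_j^{(1)}+a_{2j}\,\mu_j^{(3)}\mu_{j+1}^{(3)}\Big),
\end{equation}
where the $\mu_j^{(\cdot)}$ are Pauli matrices. The Jordan--Wigner transformation makes it quadratic, with this Jacobi matrix as one-particle Hamiltonian and with $\mu_1^{(3)}$ as the first Majorana generator~\cite{lsm,pfeuty}. By Wick's theorem, for a finite chain with positive $a_j$, the ground-state correlation of $\mu_1^{(3)}$ at the imaginary times in $A$ is $\Pf(A)$. Now apply the Trotter formula and take limits. For every $\nu$ we get a $\pm1$-valued process $(\mu(t))_{t\in\RR}$ with
\begin{equation}\label{moments}
\EE\prod_{t\in A}\mu(t)=\Pf(A),
\end{equation}
whose finite-dimensional laws are limits of marginals of Ising ferromagnets.

We work with two kinds of books. Both have a spine of spins $(\s_n)_{n\in\ZZ}$. Let $\TT=\ZZ+\frac12$, and call $n+\frac12$ a \emph{kink} if $\s_n\neq\s_{n+1}$. Each kink carries a weight $z\in(0,1]$.
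\begin{itemize}
\item The \emph{classical book} $\cC(N,z)$ is the model of Theorem~\ref{book_thm}, for any $N\geq1$, with $z=e^{-2\beta_0}$.
\item The \emph{quantum book} $\cQ(N,a,z)$ has $N$ rays $v_1,v_2,\dots$ with $\lambda=1$ and $\delta=\frac12$. Each line $v_1\times\RR$ is joined to a central line by bridges of rate $a$. The central line has deaths only at points of $\TT$, each with a priori probability $z$, and $\s_n$ is its spin on $(n-\frac12,n+\frac12)$.
\end{itemize}
For an integer $T$ let $\TT_T=\TT\cap(-T,T)$, and let $\EE_T$ denote the plus state conditioned on $\s_n=1$ for all $|n|\geq T$. By monotonicity, $\EE_T\to\el\cdot\er^1$ as $T\to\infty$. The next lemma is classical in content; compare~\cite{sml,mccoywu}.

\begin{lemma}\label{kink_lem}
Under $\EE_T$, the set of kinks equals $A\subseteq\TT_T$ with probability
\begin{equation}\label{kinks}
\frac{z^{|A|}\Pf(A)^N}{Z_{N,T}},\qquad Z_{N,T}=\sum_{A\subseteq\TT_T}z^{|A|}\Pf(A)^N,
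\end{equation}
for a critical measure $\nu$. This measure is regular for classical books, and for quantum books with $a\leq1$.
\end{lemma}

\begin{proof}
The pages are independent given the spine. We must show that one page contributes the factor $\Pf(A)$, relative to a spine without kinks.

In the quantum case, cut the ray at $v_R$, fix the spin there to be $+1$, and give the centre the index $0$. The Kramers--Wannier substitution
\[
\mu_j^{(1)}=\s^{(3)}_{j-1}\s^{(3)}_j,\qquad \mu_j^{(3)}\mu_{j+1}^{(3)}=\s_j^{(1)},\qquad \mu_1^{(3)}=\s_0^{(1)}
\]
turns the page into the chain~\eqref{chain} with $a_1=a$ and $a_2=\dots=a_{2R-1}=1$. A kink becomes an insertion of $\mu_1^{(3)}$. This gives $\Pf(A)$ for the spectral measure $\nu_R^1$ of the truncated Jacobi matrix. A free end at $v_R$ corresponds to keeping $a_{2R}=1$ as well and letting $a_{2R+1}\downarrow0$; call the resulting measure $\nu_R^0$. Both converge, as $R\to\infty$, to the measure $\nu$ with Stieltjes transform $1/(\zeta-a^2m(\zeta))$, where $m(\zeta)=\frac12(\zeta-\sqrt{\zeta^2-4})$. On $[-2,2]$ it has density
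\[
\frac{a^2\sqrt{4-\eps^2}}{2\pi\,(a^4+(1-a^2)\eps^2)},
\]
and for $a\leq1$ it has no other mass.

In the classical case, Kramers--Wannier duality identifies the factor with the correlation of the boundary spins at $A$ in the free critical half-plane. The transfer matrix along the boundary is $X_2^{1/2}X_1X_2^{1/2}$, with $X_1=\exp(\beta_c\sum_j\mu_j^{(1)})$ and $X_2=\exp(\beta_c\sum_j\mu_j^{(3)}\mu_{j+1}^{(3)})$. Up to a diagonal change of phases, it acts on the Majorana generators by $Y=Y_2^{1/2}Y_1Y_2^{1/2}$. Here $Y_1$ consists of blocks $\big(\begin{smallmatrix}\sqrt2&1\\1&\sqrt2\end{smallmatrix}\big)$ on the index pairs $(1,2),(3,4),\dots$, while $Y_2$ has the same blocks on $(2,3),(4,5),\dots$ and fixes the first basis vector $e_1$. Wick's theorem gives $\Pf(A)$, where $\nu$ is the spectral measure of $\log Y$ at $e_1$. The matrix $Y_1-xY_2^{-1}$ is tridiagonal, and its continued fraction gives
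\[
\el e_1,(Y-x)^{-1}e_1\er=\el e_1,(Y_1-xY_2^{-1})^{-1}e_1\er=\frac1{v+(\sqrt2-1)x},
\]
where $v$ is a root of $v^2+(3x-1)v/\sqrt2+x^2=0$. Stieltjes inversion yields the density
\[
\frac{1+\sqrt2}{2\pi}\cdot\frac{\sqrt{1-\sinh^2(\eps/2)}}{\cosh(\eps/2)},\qquad |\sinh(\eps/2)|\leq1,
\]
which has total mass one.

This density, and the quantum one for $a\leq1$, are decreasing in $|\eps|$ and smooth near $0$. Hence they are regular.
\end{proof}

The quantities in~\eqref{kinks} make sense for every $\nu$. Write $Z_T=Z_{3,T}$, and for $s<t$ put
\begin{equation}
D_T(s,t)=\frac1{Z_{2,T}}\sum_{A\subseteq\TT_T}z^{|A|}\Pf(A)\Pf(A\sd\{s,t\}).
\end{equation}

\begin{lemma}\label{gks_lem}
For every $\nu$, the function $D_T(s,t)$ is continuous in $s,t$ and non-decreasing in $T$. For all finite sets $B,B_1,B_2,B_3\subset\RR$,
\begin{align}
\sum_{A\subseteq\TT_T}z^{|A|}\prod_{j=1}^3\Pf(A\sd B_j)&\leq Z_T,\label{trivial}\\
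\sum_{A\subseteq\TT_T}z^{|A|}\Pf(A\sd B)\Pf(A)\Pf(A\sd\{s,t\})&\leq Z_T\,D_T(s,t).\label{key}
\end{align}
\end{lemma}

\begin{proof}
Take independent copies $\mu_1,\mu_2,\mu_3$ of the process in~\eqref{moments}, and tilt their law by $\prod_{u\in\TT_T}(1+z\mu_1(u)\mu_2(u)\mu_3(u))$. This is a limit of ferromagnets with three-spin couplings. The left side of~\eqref{trivial}, divided by $Z_T$, is the tilted expectation of $\prod_j\prod_{u\in B_j}\mu_j(u)$, so it is at most one.

In the same way, the left side of~\eqref{key}, divided by $Z_T$, is the tilted expectation of $\mu_3(s)\mu_3(t)\prod_{u\in B}\mu_1(u)$. By (P4) it increases if an infinite field forces $\mu_1\equiv1$, and it then becomes $D_T(s,t)$. Monotonicity in $T$ also follows from (P4). Continuity holds because $\EE\mu(s)\mu(s')\to1$ as $s'\to s$.
\end{proof}

\section{The critical point}

Here is our main result.

\begin{theorem}\label{main_thm}
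Let $G$ be a star-like graph with $N$ arms. Suppose that all parameters are positive, and that $\lambda_e=\lambda$ and $\delta_v=\lambda/2$ for all but finitely many $e$ and $v$. If $N\geq3$ then $\theta^1\geq\theta^0>0$. If $N\leq2$ then $\theta^0=\theta^1=0$.
\end{theorem}

Planarity is not used in the proof. By (P1), the first conclusion therefore holds on every connected, locally finite graph containing three disjoint rays. Together with~\cite{bjo}, the theorem completes the phase diagram.

\begin{corollary}\label{diagram}
For the homogeneous model on a star-like graph with $N$ arms, and for $b=0,1$, we have $\theta^b>0$ if and only if either $\lambda/\delta>2$, or $\lambda/\delta=2$ and $N\geq3$.
\end{corollary}

The proof runs as follows. We first compare $G$ with quantum books. For two pages, \eqref{kinks} is determinantal, and both the spin correlations and $D_T$ decay like a power. For three pages, we regard the kinks as a perturbation of three systems of free fermions, and show that it creates a bounded number of particles. To count the particles in two of the pages we use the modes of a current which the kinks almost conserve. The error term involves the third page, and~\eqref{key} bounds it by $D_T$. A bounded number of particles gives a ground state in Fock space, and this forces the spine to be magnetized.

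Several ingredients have precedents. The rotation symmetry between the pages is that of the Majorana form of the two-channel Kondo model~\cite{cit,tsvelik}, and our use of the current is modelled on the Friedel sum rule~\cite{langreth}. Pull-through bounds on the particle number are a standard route to ground states~\cite{frohlich,gerard}. For the spin-boson model they were combined with Ising correlation bounds in~\cite{hhs}; see also~\cite{bhkp}.

We rescale time so that $\lambda=1$.

\begin{lemma}\label{compare_lem}
Let $G$ be as in Theorem~\ref{main_thm}. Choose $I$ so large that it contains all exceptional vertices and edges, and identify the arms of $G$ with the rays of a quantum book.
\begin{enumerate}
\item[(i)] If $N=3$, there is $a\in(0,1]$ with the following property. For $e^{-a}\leq z\leq1$, the $\Phi^0$-probability that two given points of the rays are connected is at least as large in $G$ as in $\cQ(3,a,z)$.
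\item[(ii)] If $N=2$, there is $z>0$ such that the $\Phi^1$-probability that a given point of a ray lies in an unbounded component is at most as large in $G$ as in $\cQ(2,4,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{core} of a configuration on $G\times\RR$ consists of the deaths on $I$ and the bridges on edges meeting $I$. The core of the book consists of the deaths and bridges on the central line. A core affects the rays only through the wiring it induces on the endpoints of its bridges and the boundary. By (P1) it is enough to couple the two cores in a box so that one wiring is contained in the other. By (P2) we may replace each core by its independent bound in the unfavourable direction. We couple these independently in successive time windows.

(i) We may take $z=e^{-a}$. Use the windows $(n-\frac12,n+\frac12)$. Call a window \emph{good} for $G$ if it has no death on $I$ and has a bridge on each edge inside $I$. This has some probability $\eta>0$, and is independent of the bridges on the three edges leaving $I$, which have rate $\frac12$. After adding a fictitious fourth edge, these bridges form a Poisson process $X$ of rate $\frac12$ on four unit intervals.

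Encode the book's core in the window by a Poisson process $X'$ of rate $a$ on the same intervals. The first three give the bridges, and there is a death at $n+\frac12$ if and only if the fourth is empty. Choose $a\leq\frac12$ with $1-e^{-4a}\leq\eta(1-e^{-2})$. When both are conditioned to be non-empty, $X'$ is stochastically smaller than $X$. So there is a coupling in which, whenever $X'\neq\varnothing$, the window is good and $X'\subseteq X$. A path between two bridges in the book's core visits only windows with $X'\neq\varnothing$. These are all good, so the same bridges are joined in the core of $G$.

(ii) Use the windows $(n,n+1)$. Let $X_1,X_2$ be independent Poisson processes of rate one on the two edges leaving $I$. Toss a coin with probability $e^{-2}/(1+e^{-2})$ of heads. Put $X=\varnothing$ on heads. On tails, put $X=X_1$ if $X_1\neq\varnothing$, and $X=X_2$ otherwise. Then $X$ has the law of $X_1$. Use $X$ for the bridges of $G$ and $X_1\cup X_2$, which has rate two, for those of the book.

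Place a death of the book at $n+\frac12$ if the coin shows heads and, within the window, each vertex of $I$ has a death and no edge inside $I$ has a bridge. This event is independent of $X_1\cup X_2$, and we choose $z$ so that its probability is $2z/(1+z)$. When it occurs, the core of $G$ has no bridge in the window and no path across it. Hence each connection through the core of $G$ is also made through that of the book.
\end{proof}

\subsection{Two pages}

Power-law decay along a defect line is known from the work of Bariev~\cite{bariev} and of McCoy and Perk~\cite{mccoyperk}. We need a version for general $\nu$. The proof is a form of Anderson's orthogonality argument~\cite{anderson}.

\begin{proposition}\label{two_prop}
Let $\nu$ be critical, $z\in(0,1]$ and $N=2$. There are $C<\infty$ and $\alpha\in(0,1)$ such that
\begin{equation}\label{spin_decay}
\limsup_{T\to\infty}\EE_T(\s_0\s_\ell)\leq C\ell^{-\alpha}\qquad(\ell\geq1),
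\end{equation}
and, for all $T$ and all $s<t$ in $\TT_T$,
\begin{equation}\label{D_decay}
D_T(s,t)\leq C(t-s)^{-\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
Put $K(u,v)=\sgn(v-u)k(v-u)$. On $\ell^2(\TT)$, the operator $zK$ is a convolution with symbol $\ii F$, where
\[
F(x)=z\int\frac{\sin x}{\cosh\eps-\cos x}\,\nu(d\eps),\qquad |x|\leq\pi.
\]
As $\nu$ is critical, $F$ is odd, bounded, and bounded below on $(0,1]$ by a positive constant. The orthogonal operator $U=(1-zK)(1+zK)^{-1}$ therefore has a symbol $\hat U$ with $|\hat U(x)-\hat U(y)|\geq c>0$ for $-1\leq y<0<x\leq1$. Let $P$ project onto $\ell$ consecutive points of $\TT$, and let $P^\perp=1-P$. In Hilbert--Schmidt norm,
\begin{equation}\label{hs}
\begin{split}
2\|P^\perp UP\|_2^2=\|[P,U]\|_2^2
&=\iint|\hat U(x)-\hat U(y)|^2\,\frac{\sin^2(\ell(x-y)/2)}{\sin^2((x-y)/2)}\,\frac{dx\,dy}{4\pi^2}\\
&\geq c'\int_0^1\frac{\sin^2(\ell x/2)}{x}\,dx\geq4\alpha\log\ell-C
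\end{split}
\end{equation}
for some $\alpha\in(0,1)$.

Take $T$ large. Let $K_T$ be the restriction of $K$ to $\TT_T$, and set
\[
M=1+zK_T,\qquad U_T=2M^{-1}-1,\qquad\Delta_T=\|P^\perp U_TP\|_2^2.
\]
Then $\|M^{-1}\|\leq1$, and $U_T$ is orthogonal. Also $U_T\to U$ strongly, so $\Delta_T\to\|P^\perp UP\|_2^2$. With $S=1-2P$, put
\[
W=(S+zK_T)M^{-1}=P^\perp-PU_T=(1-PU_TP^\perp)(P^\perp-PU_TP).
\]
The first factor on the right has determinant one, and its inverse has norm at most two. The singular values $s_i$ of the second lie in $[0,1]$ and satisfy $\sum_i(1-s_i^2)=\Delta_T$. Since $s_i\leq e^{-(1-s_i^2)/2}$, the determinant and the adjugate satisfy
\begin{equation}\label{W}
|\det W|\leq e^{-\Delta_T/2},\qquad\|\adj W\|\leq2e^{(1-\Delta_T)/2}.
\end{equation}

Now $\Pf(A)^2$ is the principal minor of $K$ on $A$. Hence $Z_{2,T}=\det M$. If $P$ projects onto $\TT\cap(0,\ell)$, then
\[
\EE_T(\s_0\s_\ell)=\det(1+zSK_T)/\det M=\pm\det W.
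\]
With~\eqref{hs} and~\eqref{W}, this proves~\eqref{spin_decay}.

Next let $s<t$ lie outside $\TT$, and let $P$ project onto $\TT\cap(s,t)$. Let $d(A)$ be the minor of $K$ with rows $s,A$ and columns $t,A$, in that order. For even $|A|$, taking Schur complements and reordering the Pfaffian gives
\[
d(A)=(-1)^{|A\cap(s,t)|}\Pf(A)\Pf(A\cup\{s,t\}).
\]
So $Z_{2,T}D_T(s,t)$ is the even part, in $z$, of
\[
\sum_{A\subseteq\TT_T}(-1)^{|A\cap(s,t)|}z^{|A|}d(A)
=\det\begin{pmatrix}k(t-s)&K(s,\cdot)\\ zSK(\cdot,t)&1+zSK_T\end{pmatrix}.
\]
The right side equals
\[
\pm\det M\,\Big(k(t-s)\det W-zK(s,\cdot)M^{-1}(\adj W)K(\cdot,t)\Big).
\]
The vectors $K(s,\cdot)$ and $K(\cdot,t)$ have bounded $\ell^2$-norms, because $k(u)\leq C/(1+|u|)$. Changing the sign of $z$ transposes $M$ and $U_T$, and leaves $\det M$ and $\Delta_T$ unchanged. Thus~\eqref{W} gives $D_T(s,t)\leq Ce^{-\Delta_T/2}$. By continuity this extends to $s,t\in\TT$, with $\ell=t-s$. As $D_T$ is non-decreasing in $T$, we obtain~\eqref{D_decay} by letting $T\to\infty$.
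\end{proof}

\subsection{Three pages}

Let $\fh$ be the $L^2$-space of the law of $|\eps|$ under $\nu$. We work in
\[
\cF=\cF(\fh\oplus\fh)\otimes\cF(\fh),
\]
a product of fermionic Fock spaces, with vacuum $\Om_0$. Page $j$ has annihilation operators $\sa_j(\cdot)$ and number operator $\cN_j$. The fields of pages 1 and 2 anticommute, and they commute with those of page 3. Let $\cN=\cN_1+\cN_2+\cN_3$, and let $H_0$ be the second quantization of multiplication by $|\eps|$. Put
\[
\psi_j=\sa_j(1)+\sa_j(1)^*,\qquad O=\ii\psi_1\psi_2\psi_3,\qquad\sV=e^{-H_0/2}(1+zO)e^{-H_0/2}.
\]
Then $\psi_j^2=1$, $O=O^*$ and $O^2=1$, so $\sV\geq0$.

We read a product of factors $\sV$ as a time evolution, with $1+zO$ acting at the times in $\TT$. The vacuum expectation of a time-ordered product of fields factorizes, up to sign, into one Pfaffian for each page. If $O$ is inserted at the times in $A$, the result is exactly $\Pf(A)^3$. Hence $\|\sV^T\Om_0\|^2=Z_T$. Set
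\[
\Om_T=Z_T^{-1/2}\sV^T\Om_0,\qquad\Lambda=\Lambda(\nu,z)=\|\sV\|.
\]

\begin{lemma}\label{top_lem}
For every $\nu$, we have $Z_T^{1/(2T)}\to\Lambda$ and $\el\Om_T,\sV\Om_T\er\to\Lambda$. If $\Lambda$ is an eigenvalue of $\sV$, then $\Om_T$ converges to an eigenvector $\Om_\infty$ with $\el\Om_0,\Om_\infty\er>0$.
\end{lemma}

\begin{proof}
The functions $e^{-t|\eps|}$, $t>0$, span a dense subspace of $\fh$. By induction on the particle number, the vectors $\xi=e^{-t_1H_0}\psi_{j_1}\cdots e^{-t_nH_0}\psi_{j_n}\Om_0$ with $n\geq0$ and $t_i>0$ span a dense subspace of $\cF$. By Wick's theorem and~\eqref{trivial}, each satisfies $\|\sV^T\xi\|\leq\|\sV^T\Om_0\|$ for all $T$. So the spectral measure of $\sV$ in $\Om_0$ has $\Lambda$ in its support, and has an atom there if $\Lambda$ is an eigenvalue. The claims follow from the spectral theorem.
\end{proof}

The next bound is the main step.

\begin{proposition}\label{number_prop}
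If $\nu$ is regular and $z\in(0,1]$, then $\sup_T\el\Om_T,\cN\Om_T\er<\infty$.
\end{proposition}

\begin{proof}
Constants in this proof depend only on $\nu$ and $z$.

\emph{Step 1: equally spaced energies.} Fix $T$. For a large integer $L$ and $r\in\ZZ+\frac12$, put $g_r=\gamma(r/L)/\sqrt{c_LL}$, where $c_L\to1$ is chosen so that $\sum_rg_r^2=1$. The measure $\nu_L$ with mass $g_r^2$ at $r/L$ converges weakly to $\nu$. By Wick's theorem,
\[
Z_T\el\Om_T,x^{\cN_j}\Om_T\er=\sum_{A\subseteq\TT_T}z^{|A|}\Pf(A)^2\Pf_x(A),
\]
where $\Pf_x$ is the Pfaffian in which entries joining a negative time to a positive time are multiplied by $x$. So $\el\Om_T,\cN_j\Om_T\er$ is independent of $j$, and is a continuous function of finitely many values of $k$. The numbers $D_T(s,t)$, $s,t\in\TT_T$, are also continuous functions of these values. It therefore suffices to bound $\el\Om_T,(\cN_1+\cN_2)\Om_T\er$ for $\nu_L$, with $L$ large depending on $T$. We may assume that~\eqref{D_decay} holds for $\nu_L$ and this $T$, with $C$ doubled.

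For $\nu_L$, each page has one mode of energy $r/L$ for every $r>0$ with $g_r\neq0$. We add modes for the remaining $r>0$; they are empty in $\Om_T$. All vectors below are finite combinations of occupation states. For $j=1,2$ and $r>0$, let $\chi_{j,r}$ annihilate mode $r$ of page $j$, and let $\chi_{j,-r}=\chi_{j,r}^*$. For a finitely supported real sequence $f$, put $\psi_j(f)=\sqrt2\sum_rf_r\chi_{j,r}$. Then $\psi_j=\psi_j(g)$.

\emph{Step 2: the currents.} For $n\in\ZZ$ define
\[
J_n=\ii\sum_r\chi_{1,-r}\chi_{2,r+n},
\]
so that $J_n^*=J_{-n}$, and $J_n\Om_0=0$ for $n\geq0$. Writing $(g^{(n)})_r=g_{r-n}$, the anticommutation relations give
\[
[H_0,J_n]=-\frac nLJ_n,\qquad[J_n,\psi_1]=-\ii\psi_2(g^{(n)}),\qquad[J_n,\psi_2]=\ii\psi_1(g^{(n)}).
\]
Since $\psi_1^2=\psi_2^2=1$, for any real constant $c$ we get
\begin{equation}\label{commutator}
[J_n,O]=\big(\psi_2(f)\psi_2-\psi_1\psi_1(f)\big)\psi_3,\qquad f=g^{(n)}-cg.
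\end{equation}
In particular $J_0$ commutes with $\sV$, so $J_0\Om_T=0$.

In terms of the complex fermions $\Psi_r=(\chi_{1,r}+\ii\chi_{2,r})/\sqrt2$, the operator $J_n$ is the normally ordered sum $\sum_r\Psi_r^*\Psi_{r+n}$, and $J_0$ is the charge. The boson--fermion correspondence~\cite[Lecture~5]{kac} states that $[J_m,J_n]=m\delta_{m,-n}$, and that the kernel of $J_0$ in the Fock space of pages 1 and 2 has the orthogonal basis
\begin{equation}\label{basis}
J_{-n_1}\cdots J_{-n_i}\Om_0,\qquad i\geq0,\quad n_1\geq\dots\geq n_i\geq1.
\end{equation}
On the vector~\eqref{basis}, the operator $\cM=\sum_{n\geq1}n^{-1}J_n^*J_n$ has eigenvalue $i$, and $L^{-1}\sum_{n\geq1}J_n^*J_n$ has eigenvalue equal to its energy. Each $J_{-n}$ creates at most two particles. So on the kernel of $J_0$ the spectral projections satisfy $1_{\{\cM\leq i\}}\leq1_{\{\cN_1+\cN_2\leq2i\}}$. Summing the complementary projections over $i\geq0$ gives
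\begin{equation}\label{bosons}
\el\Om_T,(\cN_1+\cN_2)\Om_T\er\leq2\sum_{n\geq1}\frac1n\|J_n\Om_T\|^2.
\end{equation}

Choose $\eps_0>0$ so that $\gamma$ is positive and $C^2$ on $[-2\eps_0,2\eps_0]$. We have $\Om_T=(Z_{T-1}/Z_T)^{1/2}\sV\Om_{T-1}$ and $Z_{T-1}\leq Z_T$. Hence $\el\Om_T,H_0\Om_T\er\leq4\|H_0e^{-H_0}\|\leq2$, and
\begin{equation}\label{large}
\sum_{n>\eps_0L}\frac1n\|J_n\Om_T\|^2\leq\frac1{\eps_0}\el\Om_T,H_0\Om_T\er\leq\frac2{\eps_0}.
\end{equation}

\emph{Step 3: pulling a current through.} Let $p=n/L\in(0,\eps_0]$. Commuting $J_n$ to the right until it meets the vacuum, we find
\begin{equation}\label{pull}
J_n\sV^T\Om_0=z\sum_{i=0}^{T-1}e^{-p(i+1/2)}\,\sV^ie^{-H_0/2}[J_n,O]e^{-H_0/2}\sV^{T-1-i}\Om_0.
\end{equation}
Insert~\eqref{commutator} with $c=\gamma(p)/\gamma(0)$. The right side of~\eqref{pull} splits into two vectors. Let $\Xi$ be the one containing $\psi_1\psi_1(f)\psi_3$; the other obeys the same estimate, with pages 1 and 2 exchanged. Expanding the factors $1+zO$ gives
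\[
\|\Xi\|^2=z^2\sum_{\substack{s,t\in\TT_T\\ s<0<t}}e^{-p(t-s)}\sum_{A\subseteq\TT_T\setminus\{s,t\}}z^{|A|}E(A,s,t).
\]
Here $E(A,s,t)$ is the vacuum expectation with $O$ inserted at the times in $A$, with $\psi_1\psi_1(f)\psi_3$ at time $s$, and with its adjoint at time $t$.

Put $A'=A\cup\{s,t\}$. Page 2 contributes $\Pf(A)$ to $|E|$, and page 3 contributes $\Pf(A')$. Page 1 has $\psi_1$ at the times in $A'$, together with $\psi_1(f)$ at $s$ and $\psi_1(f)^*$ at $t$. At time separation $u$, the contraction of one of these two special fields with $\psi_1$, and that of the two with each other, are bounded in absolute value by
\[
\kappa_1(u)=2\sum_r|f_r|g_re^{-|ur|/L}\qquad\text{and}\qquad\kappa_2(u)=2\sum_rf_r^2e^{-|ur|/L},
\]
respectively. Expand the Pfaffian of page 1 along the two special fields. Its absolute value is at most
\[
\kappa_2(t-s)\Pf(A')+\sum_{\substack{u,v\in A'\\u\neq v}}\kappa_1(u-s)\kappa_1(v-t)\Pf(A'\setminus\{u,v\}).
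\]
Each Pfaffian here has the form $\Pf(A\sd B)$, with $B=\{s,t\}$ or $B=\{s,t\}\sd\{u,v\}$. All Pfaffians are non-negative, so we may fix $u,v$, extend the sum to all $A\subseteq\TT_T$, and apply~\eqref{key}. With $\bar\kappa=\sum_{u\in\ZZ}\kappa_1(u)$, and using~\eqref{D_decay}, this gives
\begin{equation}\label{Jbound}
\|J_n\Om_T\|^2\leq C\sum_{u\geq1}u^{1-\alpha}e^{-pu}\big(\kappa_2(u)+\bar\kappa^2\big).
\end{equation}

\emph{Step 4: summation.} We have $f_r=h(r/L)/\sqrt{c_LL}$, where
\[
h(\eps)=\gamma(\eps-p)-\frac{\gamma(p)}{\gamma(0)}\gamma(\eps).
\]
Since $\gamma$ is even, $h(0)=0$. Since $\gamma$ is $C^2$ near $0$, we have $|h'|\leq Cp$ on $[-\eps_0,\eps_0]$, and so $|h(\eps)|\leq Cp|\eps|$ there. Since $\gamma$ has bounded variation, $|h|\leq C$ and $L^{-1}\sum_r|h(r/L)|\leq Cp$. Splitting the sums at $|r|=\eps_0L$, we obtain
\[
\bar\kappa\leq C\sum_r|f_r|g_r\Big(1+\frac L{|r|}\Big)\leq Cp,\qquad\kappa_2(u)\leq Cp^2+Cpe^{-\eps_0|u|}.
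\]
Then~\eqref{Jbound} gives $\|J_n\Om_T\|^2\leq C(p^\alpha+p)\leq Cp^\alpha$. Therefore
\[
\sum_{1\leq n\leq\eps_0L}\frac1n\|J_n\Om_T\|^2\leq C\sum_{1\leq n\leq\eps_0L}\frac1n\Big(\frac nL\Big)^\alpha\leq C.
\]
Together with~\eqref{bosons} and~\eqref{large}, this proves the proposition.
\end{proof}

\begin{lemma}\label{ground_lem}
If $\nu$ is regular, then $\Lambda$ is an eigenvalue of $\sV$.
\end{lemma}

\begin{proof}
On the domain of $e^{H_0/2}$, consider the non-negative form
\[
Q(\xi)=\Lambda\|e^{H_0/2}\xi\|^2-\el\xi,(1+zO)\xi\er=\el e^{H_0/2}\xi,(\Lambda-\sV)e^{H_0/2}\xi\er.
\]
It is enough to find $\xi\neq0$ with $Q(\xi)=0$. Let $\xi_T$ be $e^{-H_0/2}\Om_T$, normalized. We have $\|e^{-H_0/2}\Om_T\|^2\geq\frac12\el\Om_T,\sV\Om_T\er\to\Lambda/2$. So $Q(\xi_T)\to0$ by Lemma~\ref{top_lem}, and $\el\xi_T,\cN\xi_T\er$ is bounded by Proposition~\ref{number_prop}. Pass to a subsequence along which the states $\el\xi_T,\cdot\,\xi_T\er$ converge weakly to a state $\omega$ on the $C^*$-algebra $\fA$ generated by the fields.

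Fix an orthonormal basis of $\fh$, and let $\cN^{(n)}\in\fA$ count the particles in the first $n$ modes of all three pages. The sequence $\omega(\cN^{(n)})$ is non-decreasing and bounded. Let $\varrho_n$ be the density matrix on $\cF$ which agrees with $\omega$ on the first $n$ modes and has the other modes empty. For $n'>n$, the modes $n+1,\dots,n'$ are all empty under $\varrho_{n'}$ with probability at least $1-\eta$, where $\eta=\omega(\cN^{(n')}-\cN^{(n)})$. Hence $\|\varrho_{n'}-\varrho_n\|_1\leq2\sqrt\eta+\eta$. So $\varrho_n$ converges in trace norm to a density matrix $\varrho$, which represents $\omega$.

Choose finite-rank operators $B_n\geq0$ increasing strongly to multiplication by $e^{|\eps|}-1$. The multiplicative second quantizations of $1+B_n$ belong to $\fA$ and increase to $e^{H_0}$. It follows that $\tr(\varrho e^{H_0})\leq\liminf\|e^{H_0/2}\xi_T\|^2<\infty$. As $O\in\fA$, the $\varrho$-average of $Q$ is at most $\lim Q(\xi_T)=0$. Thus $Q$ vanishes on every eigenvector of $\varrho$ with non-zero eigenvalue.
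\end{proof}

\begin{proposition}\label{three_prop}
For every $z\in(0,1]$, we have $\el\s_0\er^1>0$ in $\cC(3,z)$, and in $\cQ(3,a,z)$ if $0<a\leq1$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{kink_lem}, \ref{top_lem} and~\ref{ground_lem}, $\Om_T\to\Om_\infty$ with $\el\Om_0,\Om_\infty\er>0$. The operator $\Pi=(-1)^{\cN_3}$ fixes $\Om_0$, commutes with $H_0$ and anticommutes with $O$. Inserted at time $0$, it records the parity of the number of earlier kinks, which is $\s_0$.

Let $\varphi_\ell$ be $\s_0$ times the indicator that $\s_0=\dots=\s_\ell$. Condition the spine to be positive outside $(-T,T+\ell)$. By~\eqref{kinks}, the expectation of $\varphi_\ell$ is then $\el\Om_T,e^{-\ell H_0}\Pi\Om_T\er/\el\Om_T,\sV^\ell\Om_T\er$. Letting $T\to\infty$,
\[
\el\varphi_\ell\er^1=\Lambda^{-\ell}\el\Om_\infty,e^{-\ell H_0}\Pi\Om_\infty\er.
\]
Since $\nu(\{0\})=0$, the inner product tends to $\el\Om_0,\Om_\infty\er^2>0$ as $\ell\to\infty$. So $\el\varphi_\ell\er^1>0$ for some $\ell$. If $\el\s_0\er^1$ were zero, no point of the spine would lie in an unbounded component. By (P3) the law of the spine would then be invariant under a global spin flip. This is impossible, because $\varphi_\ell$ is odd.
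\end{proof}

\subsection{Proof of the main result}

It remains to pass to the free boundary condition. We use the convexity argument of Lebowitz~\cite{lebowitz}.

\begin{lemma}\label{free_lem}
Let $0<a\leq1$. For all but countably many $z\in(0,1)$, the book $\cQ(3,a,z)$ satisfies $\el\s_0\s_n\er^0=\el\s_0\s_n\er^1$ for all $n$.
\end{lemma}

\begin{proof}
Let $\nu_R^b$ be as in the proof of Lemma~\ref{kink_lem}. We claim that $\Lambda(\nu_R^b,z)\to\Lambda(\nu,z)$ for $b=0,1$. Realize all these models on $\fh=L^2(0,1)$, with the quantile functions $\eps_R$ and $\eps_\infty$ of $|\eps|$ as one-particle energies. This only adds decoupled modes, which do not affect $\|\sV\|$. The function $\eps_\infty$ increases continuously and strictly from $0$ to $2$, and all the measures live on $[-2,2]$. So $\eps_R\to\eps_\infty$ uniformly.

Replacing the function $1$ in the definition of $\psi_j$ by the indicator of $(\eta,1)$ changes $\|\sV\|$ by at most $3\sqrt\eta$, and decouples the modes in $(0,\eta)$. On $(\eta,1)$ we have $\eps_R/\eps_\infty\to1$ uniformly, so $e^{-H_0/2}$ converges in norm on the corresponding Fock space. The claim follows on letting $\eta\to0$.

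By Lemma~\ref{top_lem}, $\log\Lambda(\nu_R^b,z)$ is a convex function of $\log z$. The probability of a kink at $\frac12$, in the book with rays of length $R$ and boundary condition $b$, is a subgradient of it. Let $R\to\infty$. Wherever $\Lambda(\nu,\cdot)$ is differentiable, we get $\el\s_0\s_1\er^0=\el\s_0\s_1\er^1$. Now apply the second inequality of (P4) with $\s_A=\s_0\s_n$ and $\s_B=\s_n\s_{n+1}$. It shows that the ratio of the positive numbers $\el\s_0\s_n\er^0$ and $\el\s_0\s_n\er^1$ does not depend on $n\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_thm}]
Let $N\geq3$. By (P1) we may delete arms and assume that $N=3$. Take $a$ from Lemma~\ref{compare_lem}(i), and choose $z\in(e^{-a},1)$ for which Lemma~\ref{free_lem} holds. In $\cQ(3,a,z)$, Proposition~\ref{three_prop} gives
\[
\el\s_0\s_n\er^0=\el\s_0\s_n\er^1\geq(\el\s_0\er^1)^2>0\qquad\text{for all }n.
\]
By positive association, $\Phi^0((v_1,0)\leftrightarrow(v_1,n))$ is bounded below uniformly in $n$ in the book. By Lemma~\ref{compare_lem}(i) the same holds in $G$. Hence $\theta^0>0$.

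Let $N\leq2$. By (P1) we may add an arm if necessary and assume that $N=2$. Take $z$ from Lemma~\ref{compare_lem}(ii). In $\cQ(2,4,z)$, Lemma~\ref{kink_lem} and~\eqref{spin_decay} give
\[
(\el\s_0\er^1)^2\leq\el\s_0\s_\ell\er^1\leq C\ell^{-\alpha}\qquad\text{for all }\ell.
\]
So the book has no unbounded component, and therefore $\theta^1=0$ in $G$.
\end{proof}

Theorem~\ref{star_thm} is a special case.

\begin{proof}[Proof of Corollary~\ref{diagram}]
For $\lambda/\delta<2$ we have $\theta^b=0$ by the main theorem of~\cite{bjo}, and $\lambda/\delta=2$ is covered by Theorem~\ref{main_thm}. The argument of~\cite{bjo} for $\lambda/\delta>2$ uses a copy of $\ZZ$ in $G$, which does not exist when $N=1$, so we use a half-line instead. The model on a half-line is the chain~\eqref{chain} with $a_{2j-1}=2\delta$ and $a_{2j}=\lambda$. With $r=2\delta/\lambda<1$, its Jacobi matrix has the null vector $(1,0,-r,0,r^2,\dots)$. Hence $k(t)\geq\nu(\{0\})=1-r^2$ for all $t$. As $k(t)$ is the $\Phi^0$-probability that the end vertex at time $0$ is connected to the end vertex at time $t$, we get $\theta^0>0$.
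\end{proof}

\begin{proof}[Proof of Theorem~\ref{book_thm}]
The first statement follows from Proposition~\ref{three_prop} and (P4). A star-like graph with at least three arms contains the star graph with three arms, so $G\times\ZZ$ is then magnetized as well. If $G$ has at most two arms, we may assume that it has exactly two. Raise the couplings inside each layer $I\times\{n\}$ to infinity. This increases the magnetization and produces $\cC(2,e^{-2\beta_c|I|})$, which is not magnetized by~\eqref{spin_decay}.
\end{proof}

\end{document}
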